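\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\allowdisplaybreaks
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\R{\mathbb{R}}
\def\1{\mathbf{1}}
\def\lam{\lambda}
\def\Lam{\Lambda}
\def\eps{\varepsilon}
\def\cE{\mathcal{E}}
\def\cH{\mathcal{H}}
\def\sV{\mathsf{V}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\artanh}{artanh}
\newcommand{\ip}[1]{\langle #1\rangle}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defn}[theorem]{Definition}

\begin{document}

\title[Correlation decay for hard spheres in high dimensions]{Correlation decay for hard spheres up to fugacity $(3/8-o(1))^{d/2}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
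We prove that the hard sphere model in $\R^d$, with spheres of volume one, has strong spatial mixing and a unique Gibbs measure up to fugacity $(3/8-o(1))^{d/2}$. This exceeds the spectral threshold $(e/8+o(1))^{d/2}$ by an exponential factor, and it raises the lower bound on the critical density to $(0.2027-o(1))d2^{-d}$. The main step is an inequality which bounds the negative spectrum of the hard sphere interaction on an arbitrary set by an exponentially small multiple of its norm. The constant $3/8$ is optimal for this inequality.
\end{abstract}

\maketitle

\section{Introduction}

The \emph{hard sphere model} at fugacity $\lam$ is a Poisson process $\mathbf X$ of intensity $\lam$ in a region of $\R^d$, conditioned so that the balls of volume one around its points are disjoint. It is expected to have a phase transition. Its \emph{critical fugacity} $\lam_c(d)$ is the largest number below which the infinite volume Gibbs measure is unique.

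Helmuth, Perkins and Petti~\cite{HPP} used a Markov chain to show that $\lam_c(d)\ge 2^{1-d}$. G\"obel, Jenssen, Michelen, Pappik, Perkins and Schiller~\cite{GJ} recently improved this to $(e/8+o(1))^{d/2}\approx 0.5829^d$. We improve the base of the exponential to $\sqrt{3/8}\approx0.6124$.

\begin{theorem}\label{thmMain}
As $d\to\infty$, $\lam_c(d)\ge (3/8-o(1))^{d/2}$.
\end{theorem}

Let $\rho(\lam)$ be the lower limit of $\E|\mathbf X|/n$ along cubes of volume $n\to\infty$. This is a nondecreasing function of $\lam$. The \emph{critical density} $\rho_c(d)$ is its value at $\lam_c(d)$, or its limit if $\lam_c(d)=\infty$.

\begin{theorem}\label{thmDensity}
As $d\to\infty$, $\rho_c(d)\ge\left(\frac12\log\frac32-o(1)\right)d\,2^{-d}$.
\end{theorem}

The proofs have three ingredients.
\begin{enumerate}
\item We study the operator with kernel ``the spheres at $x$ and $y$ overlap'', restricted to an arbitrary set. We show that it is almost positive semidefinite if its norm is bounded (Theorem~\ref{thmOp}). This is the main work, and it is where $3/8$ arises.
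\item We apply this to the set where a new sphere can be placed. The norm is large only near a large hole, and large holes fill quickly under birth--death dynamics. A Bochner identity then gives a spectral gap in every region (Theorem~\ref{thmGap}).
\item We pass from the gap to correlation decay, and from fugacity to density, by known arguments.
\end{enumerate}

\subsection{Previous results}

The cluster expansion gives $\lam_c(d)\ge e^{-1}2^{-d}$. After~\cite{HPP}, Michelen and Perkins proved $\lam_c(d)\ge e2^{-d}$ by a recursion~\cite{MP1}, and refined this using a connective constant~\cite{MP2}.

The closest work is~\cite{GJ}, which builds on Kondratiev, Kuna and Ohlerich~\cite{KKO}. The latter proved a spectral gap for $\lam<\lam_{\rm spec}$, where $-1/\lam_{\rm spec}$ is the minimum of the Fourier transform of the exclusion ball. In~\cite{GJ} the gap is shown to imply uniqueness, strong spatial mixing and analyticity, and $\lam_{\rm spec}=(e/8+o(1))^{d/2}$ is computed. Theorem~\ref{thmMain} gains a factor $(3/e-o(1))^{d/2}>1.05^d$ over this. The density reached in~\cite{GJ}, using~\cite{JJP}, is $(\log(2/\sqrt3)-o(1))d2^{-d}$. Theorem~\ref{thmDensity} raises this constant from $0.1438$ to $0.2027$.

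We borrow several ideas. The Bochner identity comes from~\cite{KL,BCDP,KKO}. Rearrangement was used to bound overlaps of hard spheres in~\cite{JJP,GKLP}. Section~\ref{secOp} is modeled on Agmon's method for tunneling estimates~\cite{Agmon}. Its optimization problem is a variant of partial balayage~\cite{GS}, and Lemma~\ref{lemHardy} uses the computation behind the concavity of entropy power~\cite{Costa}.

\subsection{Future directions}

We do not determine the growth rate of $\lam_c(d)$, or show that it is finite. Proposition~\ref{propSharp} shows that our operator inequality fails beyond $3/8$. The example is a pair of thin shells, which should be a very unlikely set of free locations in the homogeneous model. A natural next target is $\lam_c(d)\ge(1/2-o(1))^{d/2}$, which we have not been able to prove. Our argument uses compactness, so it gives no new bound in any specified dimension.

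\section{Spatial and temporal mixing}

\subsection{Hard spheres with boundary conditions}

For bounded measurable $S\subset\R^d$, let $\mu_S$ be the hard sphere model with centers restricted to $S$. For a region $\Lam$, let $\Lam_{\rm Int}$ be the set of centers of spheres contained in $\Lam$. As in~\cite{HPP}, a boundary condition is any measurable set $\tau$ of forbidden centers, and $\mu_\Lam^\tau=\mu_{\Lam_{\rm Int}\setminus\tau}$.

\subsection{Strong spatial mixing}

Write $\|\cdot\|_{\Lam'}$ for the total variation distance between the laws of the spheres contained in $\Lam'$.

\begin{defn}
The model has \emph{strong spatial mixing} if there are $\alpha,\beta>0$ such that
\[
\|\mu_\Lam^\tau-\mu_\Lam^{\tau'}\|_{\Lam'}\le\beta|\Lam'|e^{-\alpha\dist(\tau\triangle\tau',\Lam')}
\]
for all compact $\Lam'\subseteq\Lam$ and all $\tau,\tau'$.
\end{defn}

This property implies that the Gibbs measure is unique; see~\cite{HPP}.

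\subsection{Birth--death dynamics}

From now on we rescale space so that centers must be at distance at least $1$. Let $B(x)$ be the open unit ball around $x$ and $\sV$ its volume. Set
\[
\nu=d/2,\qquad z=2^d\lam,\qquad \sigma(dx)=z\,dx/\sV .
\]
Then $\sigma$ is the intensity of the underlying Poisson process, and $\lam=(3/8)^{d/2}$ corresponds to $z=(3/2)^\nu$.

For a configuration $\eta$ in $S$, the \emph{free set} is $F=F(\eta)=S\setminus\bigcup_{x\in\eta}B(x)$. Put $D_xh(\eta)=h(\eta+x)-h(\eta)$. The birth--death dynamics has the bounded generator
\[
L_Sh(\eta)=\int_FD_xh(\eta)\,\sigma(dx)-\sum_{x\in\eta}D_xh(\eta-x).
\]
The definition of $\mu_S$ gives, for $\kappa\ge0$,
\begin{equation}\label{eqGNZ}
\E\sum_{x\in\eta}\kappa(\eta-x,x)=\E\int_F\kappa(\eta,x)\,\sigma(dx).
\end{equation}
So the dynamics is reversible, with Dirichlet form $\cE_S(h)=\E\int_F(D_xh)^2\sigma(dx)$.

\subsection{New results}

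Let $Kh(x)=\sV^{-1}\int_{B(x)}h$ be the averaging operator on $L^2(\R^d)$.

\begin{theorem}\label{thmOp}
Let $1<\zeta<3/2$. There is $c>0$ such that the following holds for large $d$. If $\varrho\colon\R^d\to[0,\zeta^\nu]$ is measurable, has bounded support, and satisfies $\|\sqrt\varrho K\sqrt\varrho\|\le1$, then
\[
\sqrt\varrho K\sqrt\varrho\succeq-e^{-cd}.
\]
\end{theorem}

\begin{theorem}\label{thmGap}
Let $1<\zeta<3/2$, let $d$ be large and let $z\le\zeta^\nu$. Then $\operatorname{Var}_{\mu_S}h\le2\cE_S(h)$ for every bounded measurable $S$ and every $h\in L^2(\mu_S)$.
\end{theorem}

The next implication is essentially from~\cite{GJ}; see also~\cite{BCC}. We include a short proof in our setting.

\begin{theorem}\label{thmSSM}
Fix $d$ and $z$. If the conclusion of Theorem~\ref{thmGap} holds, then the model has strong spatial mixing.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thmMain}]
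For every $\zeta<3/2$ and large $d$, Theorems~\ref{thmGap} and~\ref{thmSSM} give strong spatial mixing at all $\lam\le(\zeta/4)^{d/2}$.
\end{proof}

\subsection{Notation and conventions}

Except in Proposition~\ref{propSharp}, $\zeta\in(1,3/2)$ is fixed, $z\le\zeta^\nu$, and $d$ is large. Norms and inner products of functions are those of $L^2$ for Lebesgue measure. The symbol $\succeq$ compares quadratic forms.

\section{A spectral gap for the hard sphere model}

In this section we deduce Theorem~\ref{thmGap} from Theorem~\ref{thmOp}.

\subsection{The interaction on the free set}

Few unit balls can cover a noticeable part of a set of mass at least one.

\begin{lemma}\label{lemRiesz}
Suppose $1\le\sigma(A)<\infty$, and let $A^\sharp=\{x:\sigma(A\cap B(x))\ge d^{-3}\sigma(A)\}$. Then $\sigma(A^\sharp)\le(3/5)^\nu$.
\end{lemma}

\begin{proof}
Let $b$ and $r$ be the radii of balls with the same volumes as $A$ and $A^\sharp$. Then $b^2\ge2/3$, and it suffices to show $r^2\le2/5$. Suppose not, and let $X,Y$ be independent and uniform in $B(0)$. The Riesz rearrangement inequality~\cite[Theorem~3.7]{LL} says that replacing two sets by centered balls of the same volumes does not decrease the measure of pairs at distance less than $1$. Hence $\P(|bX-rY|<1)\ge d^{-3}$. But outside an event of exponentially small probability, $|X|^2,|Y|^2\ge0.99$ and $|X\cdot Y|\le0.01$. In that case $|bX-rY|^2\ge0.98(b^2+r^2)>1$, a contradiction.
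\end{proof}

\begin{lemma}\label{lemFree}
Let $F$ be bounded and measurable, and put $M_F(y)=\sup_{x\in F\cap B(y)}\sigma(F\cap B(x)\setminus B(y))$. For all $\varphi\in L^2(F)$,
\[
\iint_{F\times F}\1_{|x-y|<1}\varphi(x)\varphi(y)\,d\sigma\,d\sigma\ge-e^{-cd}\int_F(3+2M_F)\varphi^2\,d\sigma .
\]
\end{lemma}

\begin{proof}
Let $\deg x=1+\sigma(F\cap B(x))$. Call an ordered pair $(x,y)\in F^2$ with $|x-y|<1$ \emph{exceptional} if $\deg x\ge2$ and $y\in(F\cap B(x))^\sharp$. The kernel of exceptional pairs has row integrals at most $(3/5)^\nu$ and column integrals at most $(3/2)^\nu$. By Schur's test its norm on $L^2(\sigma)$ is at most $1/2$.

If $(x,y)$ is not exceptional, then $\deg x\le2+2M_F(y)$. For pairs that are exceptional in neither order, use
\[
2|\varphi(x)\varphi(y)|\le\frac{\deg x}{\deg y}\varphi(y)^2+\frac{\deg y}{\deg x}\varphi(x)^2 .
\]
Altogether, the double integral is at most $\int_F(3+2M_F)\varphi^2d\sigma$ in absolute value. This says that $\varrho=z\1_F/(3+2M_F)$ satisfies the hypothesis of Theorem~\ref{thmOp}, whose conclusion is the lemma.
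\end{proof}

\subsection{Large holes fill quickly}

\begin{lemma}\label{lemHoles}
Fix $S$ and $y\in\R^d$, and let $M(\eta)$ be the supremum of $\sigma(F(\eta)\cap B(x))$ over $x\in B(y)$ with $\eta\cap B(x)=\emptyset$. Under $\mu_S$,
\[
\E[M\varphi^2]\le Cd^3\,\E\varphi^2+C\cE_S(\varphi)
\]
for all $\varphi$, where $C$ is an absolute constant. (An empty supremum is $0$.)
\end{lemma}

\begin{proof}
Let $W$ be an $e^{-d}$-net of $B(y)$ with $|W|\le(3e^d)^d$. For $w\in W$, let $B_w$ be the open ball of radius $1-e^{-d}$ around $w$, and put $n_w=|\eta\cap B_w|$ and $m_w=\sigma(F\cap B_w)$. Then $M'=\max\{m_w:n_w=0\}$ is at least $M-1$. Set
\[
p=\lceil\log_2|W|\rceil+1=O(d^2),\qquad \Phi=1+\sum_we^{-n_w}m_w^p,\qquad \pi_w=e^{-n_w}m_w^p/\Phi .
\]
Since $\pi_w\le e^{-n_w}\zeta^{\nu p}$, we have $\sum_w\pi_wn_w=O(d^3)$. If $M'\ge2$, the constant term and the terms with $m_w<M'/2$ contribute at most $(M')^p$ to $\Phi$. The other terms contribute at least this much, so $\sum_{m_w\ge1}\pi_wm_w\ge M'/4$.

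For $x\in F$, let $\kappa(\eta,x)\le1$ be the sum of $\pi_w(\eta)$ over those $w$ with $m_w\ge1$ and $x\in B_w\setminus(F\cap B_w)^\sharp$. By Lemma~\ref{lemRiesz}, $\int_F\kappa\,d\sigma\ge(M-3)/8$. For each such $w$, adding $x$ increases $n_w$ by one, multiplies $m_w$ by at least $1-d^{-3}$, and does not increase $\Phi$. Thus $\pi_w(\eta)\le3\pi_w(\eta+x)$, and
\[
\sum_{x\in\eta}\kappa(\eta-x,x)\le3\sum_w\pi_wn_w=O(d^3).
\]
Now integrate $\varphi(\eta)^2\le2\varphi(\eta+x)^2+2(D_x\varphi)^2$ against $\kappa(\eta,x)\sigma(dx)$ and apply~\eqref{eqGNZ}.
\end{proof}

\subsection{Proof of Theorem~\ref{thmGap}}

Write $S_y=S\setminus B(y)$. Conditioned on $y\in F$, the configuration has law $\mu_{S_y}$. On this event a direct calculation gives
\[
-D_yL_Sh=D_yh+\int_{F\cap B(y)}D_xh\,\sigma(dx)-L_{S_y}D_yh .
\]
Substituting into $\E(L_Sh)^2=\cE_S(h,-L_Sh)$ yields the Bochner identity
\[
\E(L_Sh)^2=\cE_S(h)+\E\iint_{F\times F}\1_{|x-y|<1}D_xh\,D_yh\,d\sigma\,d\sigma+\int_S\mu_S(y\in F)\,\cE_{S_y}(D_yh)\,\sigma(dy).
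\]
Bound the middle term by Lemma~\ref{lemFree}. Then, for each $y$, apply Lemma~\ref{lemHoles} in $S_y$ to $\varphi=D_yh$, noting that $M_F(y)\le M$. This shows that the middle term is at least $-O(d^3e^{-cd})$ times the sum of the other two. Hence $\E(L_Sh)^2\ge\frac12\cE_S(h)$, and the spectrum of $-L_S$ lies in $\{0\}\cup[\frac12,\infty)$. Finally, $\cE_S(h)=0$ forces $h=h(\emptyset)$ almost surely. \qed

\section{The operator inequality}\label{secOp}

We work on a flat torus, large enough that $\sqrt\varrho K\sqrt\varrho$ is unchanged. All estimates are uniform in the torus. Let $H=-\Delta$.

The negative part of $K$ lies at energies $H>\nu^2$. We will show that if a function $h$ has substantial weight there, then $|h|$ makes an exponentially larger contribution at lower energies, where $K$ is positive. The link is a Brownian motion which starts from $|h|$ and is absorbed in an optimal way.

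\subsection{The symbol of $K$}

We have $K=j(\sqrt H)$, where $j(k)=\nu!\,(2/k)^\nu J_\nu(k)$. Define
\[
g(x)=\tfrac12\Big(1-q+\log\frac{1+q}2\Big)\quad(0\le x\le1,\ q=\sqrt{1-x}),\qquad
g(x)=\tfrac12\log\frac e2+\tfrac14\log x\quad(x\ge1).
\]
Then $g(0)=0$ and $0<g'\le1/4$. On $(0,1)$ we have $g'=\frac1{4(1+q)}$ and $g''=\frac1{8q(1+q)^2}$.

Let $\ell(y)=\artanh y-y$. We use the following standard facts~\cite[\S\S10.14, 10.19, 10.21]{DLMF}: $|J_\nu|\le1$; the function $j$ is positive and decreasing on $[0,\nu]$; and $J_\nu(\nu\sqrt x)=e^{-\nu\ell(q)+o(\nu)}$ for fixed $0<x\le1$. With Stirling's formula they give, uniformly in $x$,
\begin{equation}\label{eqSymbol}
j(\nu\sqrt x)=e^{-2\nu g(x)+o(\nu)}\quad(x\le1),\qquad |j(\nu\sqrt x)|\le e^{-2\nu g(x)+o(\nu)}\quad(x\ge1).
\end{equation}
Set
\[
G=e^{-2\nu g(H/\nu^2)},\qquad R(u)=\ip{u,Gu}+\zeta^{-\nu}\|u\|^2 .
\]
The constant $3/2$ will come from the case $q=0$ of the identity
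\begin{equation}\label{eqIdentity}
2\ell\Big(\frac{1-q}2\Big)+2g(1-q^2)=\log\frac{3-q}2 .
\end{equation}

Fix $0<q_0<\min\{3-2\zeta,1/9\}$ and let $x_0=1-q_0^2$. Let $\tilde g=g$ on $[0,x_0]$, and $\tilde g(x)=g(x_0)+\frac{1-q_0}4\log(x/x_0)$ for $x\ge x_0$. Then $\tilde g'$ is Lipschitz, $2\tilde g(4)>\log\frac32$, and $g-\tilde g$ is bounded below by a positive constant on $[1,\infty)$.

\subsection{Optimal absorption}

Let $u>0$ be smooth, $0<E\le4\nu^2$ and $\Gamma=8\nu^2$. Call a measurable function $U$ with values in $[0,\Gamma]$ \emph{admissible} if $\cH=H-E+U$ has positive lowest eigenvalue. In that case $\cH^{-1}$ and $e^{-t\cH}$ map nonzero nonnegative functions to positive ones. Define
\[
w(E)=\inf_U\|U\cH^{-1}u\| .
\]
The choice $U\equiv\Gamma$ gives $w(E)\le2\|u\|$.

\begin{lemma}\label{lemAbs}
\leavevmode
\begin{enumerate}
\item[(a)] The infimum is attained. For a minimizer put $v=\cH^{-1}u$, $f=Uv$ and $\phi=\cH^{-1}(Uf)$. Then $v$ and $\phi$ are positive and lie in $W^{2,p}$ for all $p<\infty$, and
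\[
U=\min\{\phi/v,\Gamma\},\qquad H\phi\le E\phi,\qquad \ip{u,\phi}=\|f\|^2=w(E)^2,\qquad\|\phi\|\le2w(E).
\]
\item[(b)] If $\Phi\ge0$ and $H\Phi\le E\Phi$ weakly, then $\ip{u,\Phi}\le w(E)\|\Phi\|$.
\item[(c)] If $|h|\le u$ and $0<E'<E$, then $\|\1_{H\le E'}h\|\le(1-(E'/E)^2)^{-1/2}w(E)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Integrating $\cH v=u$ gives $E\int v=\int f-\int u$. So along a minimizing sequence $v$ is bounded in $L^1$, and by elliptic regularity in every $W^{2,p}$. Pass to a subsequence on which $v$ converges uniformly and $U$ weakly. The limit solves $\cH v=u$ with $v\ge(H+\Gamma)^{-1}u>0$. Hence the limiting $U$ is admissible, and it is a minimizer.

The first variation of $\frac12\|f\|^2$ in $U$ is $\int\delta U\,v(f-\phi)$. So $U=\Gamma$ where $f<\phi$, and $U=0$ where $f>\phi$. The second case is impossible, because $U=0$ gives $f=0<\phi$. Thus $f=\min\{\phi,\Gamma v\}$, and $(H-E)\phi=\Gamma(f-\phi)\le0$. This also gives $\|\phi\|=\|\Gamma(H-E+\Gamma)^{-1}f\|\le2\|f\|$. Finally $\ip{u,\phi}=\ip{v,Uf}=\|f\|^2$.

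(b) We have $\ip{u,\Phi}=\ip{(H-E)v,\Phi}+\ip{f,\Phi}\le\ip{f,\Phi}$.

(c) Let $h_0=\1_{H\le E'}h$ and $\mathbf h=((H/E)^nh_0)_{n\ge0}$. This $\ell^2$-valued function satisfies $|\Delta\mathbf h|\le E|\mathbf h|$ pointwise. By Kato's inequality $\Delta|\mathbf h|\ge-|\Delta\mathbf h|$, part (b) applies to $\Phi=|\mathbf h|$. Therefore
\[
\|h_0\|^2\le\ip{u,\Phi}\le w(E)(1-(E'/E)^2)^{-1/2}\|h_0\|.\qedhere
\]
\end{proof}

\begin{prop}\label{propMain}
For every $\eps>0$ and all large $d$, every smooth $u>0$ satisfies
\[
w(\nu^2x)^2\le e^{2\nu(\tilde g(x)+\eps)}R(u)\qquad\text{for all }0<x\le4 .
\]
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thmOp}]
Apply Lemma~\ref{lemAbs}(c) with $E'=\nu^2x$, $E=E'+\nu$ and $u=\sqrt{h^2+\delta}$, for smooth $h$. Letting $\delta\to0$ and using density, we get for all real $h\in L^2$
\[
\|\1_{H\le\nu^2x}h\|^2\le e^{2\nu\tilde g(x)+o(\nu)}R(|h|)\qquad(1\le x\le3).
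\]
Split $[1,3]$ into intervals of length $1/\nu$. For $x>3$ use $\|h\|^2\le\zeta^\nu R(|h|)$ and $2g(3)>\log\frac32$. With $G_+=G\1_{H>\nu^2}$, this gives $\ip{h,G_+h}\le e^{-c'\nu}R(|h|)$ for some $c'>0$.

Let $N=\|\sqrt\varrho G\sqrt\varrho\|$ and $N_+=\|\sqrt\varrho G_+\sqrt\varrho\|$. Taking $h$ to be $\sqrt\varrho$ times a unit vector gives $N_+\le e^{-c'\nu}(N+1)$. By~\eqref{eqSymbol}, $K\succeq e^{-o(\nu)}G-e^{o(\nu)}G_+$, so the hypothesis gives $N\le e^{o(\nu)}(1+N_+)$. Hence $N_+\le e^{-c'\nu+o(\nu)}$. Since $\sqrt\varrho K\sqrt\varrho\succeq-e^{o(\nu)}N_+$, the theorem follows.
\end{proof}

It remains to prove Proposition~\ref{propMain}. We will often use that for positive $h,\psi$ and $Z=\log(h/\psi)$,
\begin{equation}\label{eqLog}
\psi^{-2}\dv(\psi^2\nabla Z)+|\nabla Z|^2=H\psi/\psi-Hh/h .
\end{equation}

\subsection{A Hardy inequality}

For $x>0$ define $p_x$ on $[0,\infty)$ by
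\[
p_x(\ell(y))=\frac{xy^2}{1-y^2}\qquad(0\le y<1).
\]
It satisfies $p_x(p_x')^2=4(x+p_x)^3$. Since $\ell(y)\le y^3/(3(1-y^2))$, we also have $p_x(\alpha)\ge x\alpha^{2/3}$.

A \emph{profile for $x$} is a nondecreasing, eventually constant $C^2$ function $p$ on $[0,\infty)$ with $p(0)=0$ and $\sup p(p')^2/(x+p)^3<4$. Profiles approximate $p_x$ locally uniformly: solve $p'=(2-\delta)(x+p)^{3/2}(p+\delta)^{-1/2}$ and flatten the solution beyond $1/\delta$. Given a profile, put $P(a)=\nu^2p(a/\nu)$ for $a\ge0$, and $P(a)=2\Gamma a$ for $a<0$.

\begin{lemma}\label{lemHardy}
Let $E/\nu^2\to x>0$, let $p$ be a profile for $x$, and let $v,f$ be as in Lemma~\ref{lemAbs}. For large $d$ there is $\psi>0$ with $\|\psi\|\le\|f\|$ such that $a=\log(v/\psi)$ satisfies
\[
H\psi=(E+P(a))\psi,\qquad P(a)\ge-\Gamma .
\]
In particular $H\succeq E+P(a)$.
\end{lemma}

\begin{proof}
The function $e^{1/2}v$ is a supersolution of the equation, and the constant $\min v$ is a subsolution. Monotone iteration gives a solution between them, so $a\ge-1/2$. It lies in $W^{3,r}$ for all $r<\infty$. A positive solution gives the stated form inequality, so only the bound on $\|\psi\|$ needs proof.

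Suppose it fails, and rescale $u$ and $\psi$ so that $\|f\|\le\|\psi\|=1$. In this proof $[\,\cdot\,]$ denotes the integral against $\psi^2$. Then $[U^2]=\int f^2e^{-2a}\le3$. By~\eqref{eqLog}, for Lipschitz $\chi\ge0$,
\begin{equation}\label{eqTest}
[(\chi-\chi')(a)|\nabla a|^2]\le[\chi(a)(P(a)+U)].
\end{equation}
Write $P(a)=P_+-P_-$ and $V=E+P_+$. Taking $\chi=1$, and then $\chi=\max\{-P,0\}$, gives
\[
[|\nabla a|^2]=O(\nu^2),\qquad[P_-^2]\le3,\qquad[|\nabla P_-|^2]=O(\nu^2).
\]

Let $b=\nabla\log\psi$, so that
\begin{equation}\label{eqRiccati}
\dv b+|b|^2=-V+P_- .
\end{equation}
Integrating against $\psi^2$ gives $[|b|^2]=O(\nu^2)$, and so $[b\cdot\nabla V]=O(\nu^3)$. Integrating against $V\psi^2$ then gives
\[
M:=[V|b|^2]=[V^2]+O(\nu^3),
\]
which is of order $\nu^4$. Taking the gradient of~\eqref{eqRiccati} and integrating against $b\psi^2$ gives
\[
Q:=[|\nabla b|^2]=[b\cdot\nabla V]+O(\nu^2).
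\]

We bound $Q$ in two ways. Pointwise, $2\nu|\nabla b|^2\ge(\dv b)^2$ and $(V+|b|^2)^2\ge4V|b|^2$. Thus $\sqrt{2\nu Q}\ge2\sqrt M-2$, that is, $Q\ge(2-o(1))M/\nu$.

Next use~\eqref{eqTest} with $\chi=(P')^2/(E+P)$ on $[0,\infty)$, extended by a constant to the left. Here $\chi=O(1)$ and $\chi'=O(1/\nu)$. Since $p$ is a profile, $\chi P_+\le(4-\delta)V^2/\nu^2$ for a fixed $\delta>0$. Hence
\[
[|\nabla V|^2/V]\le[\chi|\nabla a|^2]\le(4-\delta+o(1))M/\nu^2 .
\]
By Cauchy--Schwarz, $Q\le(\sqrt{4-\delta}+o(1))M/\nu$. This contradicts the lower bound.
\end{proof}

\subsection{The worst energy}

Suppose Proposition~\ref{propMain} fails for some $\eps>0$ along a sequence $d\to\infty$. We pass to subsequences freely. Choose $x_d\in(0,4]$ maximizing $\nu^{-1}\log w(\nu^2x_d)-\tilde g(x_d)$ to within $1/\nu$, and assume $x_d\to x$. Let $E=\nu^2x_d$, rescale $u$ so that $w(E)=1$, and take $U,\cH,v,f,\phi$ from Lemma~\ref{lemAbs}. Then
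\begin{equation}\label{eqFail}
R(u)\le e^{-2\nu(\tilde g(x)+\eps)+o(\nu)} .
\end{equation}
Since $\|u\|\ge1/2$, we may assume that $\nu^{-1}\log\|u\|\to\alpha_0$, where
\begin{equation}\label{eqAlpha}
0\le2\alpha_0\le\log\zeta-2\tilde g(x).
\end{equation}
In particular $x<4$. Also $\phi\le e^{(E-H)/4\nu}\phi$ and $e^{-H/2\nu}\preceq G$, so $1=\ip{u,\phi}\le2e^{\nu x_d/4}R(u)^{1/2}$. By~\eqref{eqFail} this forces $x>0$. For small fixed $\delta$ of either sign, the choice of $x_d$ now gives
\begin{equation}\label{eqMax}
w(E+\nu^2\delta)\le\exp\big(\nu(\tilde g(x+\delta)-\tilde g(x))+o(\nu)\big).
\end{equation}

Let $\theta=\tilde g'(x)$ and $u_t=e^{-t\cH}u$. For $0<s\le\infty$ define
\[
v_s=\int_0^{s/\nu}u_t\,dt\le v,\qquad m_s=v_s\phi,\qquad a_s=\tfrac12\log(v_s/\phi).
\]
One can think of $m_s$ as the occupation density of a diffusion up to time $s/\nu$, and of $a_s$ as its distance from absorption. We have
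\begin{equation}\label{eqDiv}
\dv(2m_s\nabla a_s)=Ufv_s+\phi u_{s/\nu}-\phi u .
\end{equation}
Integrating gives $\int Ufv_s+\ip{\phi,u_{s/\nu}}=1$, so $\ip{\phi,u_t}\le1$ for all $t$. Testing~\eqref{eqDiv} against a primitive of a bounded function $\chi\ge0$, evaluated at $a_s$, gives
\begin{equation}\label{eqFlux}
\int\chi(a_s)|\nabla a_s|^2m_s\le\frac12\int_\R\chi .
\end{equation}

For finite $s$ we have $\nu\int m_s\le s$, $\int m_se^{2a_s}\le\|u\|^2$ and $\int m_se^{-2a_s}\le4$. So we may assume that, for $s=\theta$ and all rational $s<\theta$, the image of the measure $\nu m_s$ under $a_s/\nu$ converges weakly to a measure $\pi_s$ on $[0,\alpha_0]$.

We first use~\eqref{eqMax} at slightly lower energies.

\begin{lemma}\label{lemDown}
For rational $s<\theta$, the measure $\pi_s$ has mass $s$. It has a bounded density, and this density is at most $1/(2p_x)$.
\end{lemma}

\begin{proof}
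Fix a small $\delta>0$ and let $\gamma=\delta(\theta-s)/4$. Let $v^-,f^-$ be given by Lemma~\ref{lemAbs} at energy $E-\nu^2\delta$. Apply Lemma~\ref{lemHardy} to them, with a profile $p$ for $x-\delta$, to get $\psi$ and $a^-=\log(v^-/\psi)$. Since $p_{x-\delta}(\gamma/2)$ is at least a constant times $\delta^{2/3}$, we may assume $p(\gamma/2)\ge2\delta$. Because $H\phi\le E\phi$, every Lipschitz $h$ satisfies
\begin{equation}\label{eqHardyUse}
\int(P(a^-)-\nu^2\delta)h^2\le\int(|\nabla h|^2-Eh^2)\le\int\phi^2|\nabla(h/\phi)|^2 .
\end{equation}

We compare $a^-$ with $a_s$. Let $r=(\cH+\nu^2\delta)^{-1}f^-$. From $(\cH+\nu^2\delta)v^-\ge u-f^-$ we get $v^-+r\ge e^{-\nu\delta s}v_s$. For small $\delta$, \eqref{eqMax} gives $\|\psi+r\|\le2\|f^-\|\le e^{-\nu\delta s-3\nu\gamma}$. Hence the set
\[
\mathcal B=\{a_s<-\nu\gamma/2\}\cup\{\psi+r>e^{-\nu\delta s-2\nu\gamma}\sqrt{m_s}\}
\]
satisfies $\int_{\mathcal B}m_s\le5e^{-\nu\gamma}$. Outside $\mathcal B$ we have $v^-+r\ge e^{a_s+2\nu\gamma}(\psi+r)$, and therefore
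\begin{equation}\label{eqCompare}
a^-\ge a_s+2\nu\gamma\ge\max\{a_s,0\}+\nu\gamma .
\end{equation}

Take $h=\sqrt{m_s}\,\chi(a_s/\nu)$ in~\eqref{eqHardyUse}, with $\chi$ smooth and compactly supported. By~\eqref{eqFlux} the right side is at most $\frac\nu2\int_\R(\chi+\chi'/\nu)^2$. Dividing by $\nu$ and using~\eqref{eqCompare}, we obtain
\[
\int(p(\alpha+\gamma)-\delta)\chi(\alpha)^2\,d\pi_s(\alpha)\le\frac12\int_\R\chi^2 .
\]
So $\pi_s$ has density at most $1/(2\delta)$. Letting $p\to p_{x-\delta}$ and then $\delta\to0$ gives the bound $1/(2p_x)$.

For the mass it suffices to show $\int Ufv_s\to0$, since then $\ip{\phi,u_t}\to1$ uniformly for $t\le s/\nu$. We have $Ufv_s\le\min\{\Gamma m_s,\phi^2\}$. By~\eqref{eqCompare} it is thus enough to show $\int_{a^-\ge\nu\gamma}\phi^2\to0$.

Both $h=v^-$ and $h=\psi$ satisfy $Hh\ge-\Gamma h$, so~\eqref{eqLog} gives $\int\phi^2|\nabla\log(h/\phi)|^2\le4(E+\Gamma)$ for each. Hence $\int\phi^2|\nabla a^-|^2=O(\nu^2)$. Now take $h=\phi\chi(a^-/\nu)$ in~\eqref{eqHardyUse}, where $\chi$ rises from $0$ to $1$ on $[\gamma/2,\gamma]$. This gives $\nu^2\delta\int_{a^-\ge\nu\gamma}\phi^2=O(1)$.
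\end{proof}

From now on write $m=m_\theta$, $a=a_\theta$ and $\Theta(\alpha)=\pi_\theta([0,\alpha])$. For $s<\theta$ we have $a\ge a_s$ and $\nu\int m_se^{2(a-a_s)}=\nu\int m\le\theta$. So the image of $\nu m_s$ under $a/\nu$ also converges to $\pi_s$. It follows that $\pi_s$ increases to $\pi_\theta$ as $s\uparrow\theta$. Thus $\pi_\theta$ has mass $\theta$ and density at most $1/(2p_x)$.

The next lemma is where we use $\zeta<3/2$ in an essential way.

\begin{lemma}\label{lemNumbers}
We have $x<x_0$, and $\Theta(\alpha)^2>\alpha g''(x)$ for some $\alpha>0$.
\end{lemma}

\begin{proof}
Let $y_*=2x\theta$, and define $\bar y$ by $\ell(\bar y)=\alpha_0$. Since $\int_0^{\ell(y)}d\alpha/(2p_x)=y/(2x)$, the properties of $\pi_\theta$ give
\[
y_*\le\bar y,\qquad 2x\Theta(\ell(y))\ge y-(\bar y-y_*)\quad(0\le y\le\bar y).
\]
If $x\ge x_0$, then $y_*=(1-q_0)/2$, and~\eqref{eqAlpha} and~\eqref{eqIdentity} give $\zeta\ge(3-q_0)/2$. This contradicts the choice of $q_0$. So $x<x_0$, and $y_*=(1-q)/2$ with $q=\sqrt{1-x}$.

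Since $4x^2g''(x)=(1-q)^2/(2q)$, it remains to find $y\in(\bar y-y_*,\bar y]$ with
\[
(y-\bar y+y_*)^2/\ell(y)>(1-q)^2/(2q).
\]
If $q\ge1/9$, take $y=\bar y$. We need $2\alpha_0<q$, and~\eqref{eqAlpha} gives $2\alpha_0<q+\log\frac3{e(1+q)}<q$.

If $q<1/9$, then~\eqref{eqAlpha} and~\eqref{eqIdentity} give $2\ell(\bar y)-2\ell(y_*)\le\log\frac3{3-q}\le\frac q{3-q}$. As $\ell$ is convex and $\ell'(y_*)\ge16/65$, we get $\bar y-y_*\le3q/4$. Take $y=2q$. Then $\ell(y)\le3q^3$, so the left side is at least $25/(48q)>1/(2q)$.
\end{proof}

We now use~\eqref{eqMax} at slightly higher energies, to show that the diffusion slows down before it is absorbed.

\begin{lemma}\label{lemUp}
$\limsup_{\alpha\to0}\Theta(\alpha)/\alpha=\infty$.
\end{lemma}

\begin{proof}
Suppose $\Theta(\alpha)=O(\alpha)$. Fix a small $\delta>0$, let $\beta=(3\delta/x)^{3/2}$, and choose a profile for $x$ with $p(\beta)\ge2\delta$. Lemma~\ref{lemHardy} gives $\psi$ with $\|\psi\|\le1$. Put
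\[
a^+=\log(v/\psi),\qquad Y=\max\{\nu^2\delta+1-P(a^+),0\}\le2\Gamma .
\]
Then $Y\le\nu^2\delta+1$ where $a^+\ge0$, and $Y=0$ where $a^+\ge\nu\beta$. For each fixed $\gamma>0$ we have $\psi\le e^{\nu\gamma}\sqrt m$, and hence $a^+\ge a-\nu\gamma$, outside a set of $m$-measure at most $e^{-2\nu\gamma}$. Since $\pi_\theta$ has no atoms,
\begin{equation}\label{eqY}
\limsup\nu^{-1}\int Ym\le\delta\,\Theta(\beta)=O(\delta^{5/2}).
\end{equation}

By Lemma~\ref{lemHardy}, $H-E-\nu^2\delta+Y\succeq1$. Let $\Phi=(H-E-\nu^2\delta+Y)^{-1}\phi$. Then $\|\Phi\|\le2$ and $(H-E-\nu^2\delta)(\Phi+\phi)\le0$. So Lemma~\ref{lemAbs}(b) gives $\ip{u,\Phi}\le4w(E+\nu^2\delta)$. Also $(H-E-\nu^2\delta+Y)\phi\le2\Gamma\phi$, so $B=\log(2\Gamma\Phi/\phi)$ is nonnegative. By~\eqref{eqLog},
\begin{equation}\label{eqB}
\phi^{-2}\dv(\phi^2\nabla B)+|\nabla B|^2\le Y-\nu^2\delta .
\end{equation}

Integrate~\eqref{eqB} against $m=\phi^2e^{2a}$. By~\eqref{eqDiv} and Jensen's inequality, the first term contributes at least $-\int\phi uB\ge-\log\ip{u,2\Gamma\Phi}$. Using~\eqref{eqMax}, \eqref{eqY} and $\nu\int m\to g'(x)$, we get
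\[
\limsup\nu^{-1}\int m|\nabla B|^2\le\tfrac12g''(x)\delta^2+O(\delta^{5/2}).
\]

Next integrate~\eqref{eqB} against $m\chi(a/\nu)$, where $0\le\chi\le1$ is smooth and compactly supported. By Cauchy--Schwarz and~\eqref{eqFlux},
\[
\nu^2\delta\int m\chi-\int Ym\le\int m\Big(2\chi+\frac{\chi'}\nu\Big)\nabla a\cdot\nabla B\le\Big(2\nu\int_\R\chi^2+o(\nu)\Big)^{1/2}\Big(\int m|\nabla B|^2\Big)^{1/2}.
\]
Divide by $\nu\delta$. Let $d\to\infty$, then $\delta\to0$, and then $\chi\to\1_{[0,\alpha]}$. We obtain $\Theta(\alpha)^2\le\alpha g''(x)$ for every $\alpha$, contradicting Lemma~\ref{lemNumbers}.
\end{proof}

\subsection{Proof of Proposition~\ref{propMain}}

We join two copies of the diffusion at a point where they move slowly. Their starting points will turn out to be at distance close to $1$, which makes $\ip{u,Gu}$ too large for~\eqref{eqFail}.

Note that $\theta=\frac1{4(1+q)}\in[\frac18,\frac14]$. Fix a small $\eta>0$ and a rational $s\in(\theta-\eta,\theta)$. By Lemmas~\ref{lemDown} and~\ref{lemUp} we can fix $\alpha\in(0,\eta)$ with
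\[
6\alpha\le\eta^4\Theta(\alpha),\qquad\pi_s([0,2\alpha])\le\Theta(\alpha)/20 .
\]
Below, $C$ denotes constants independent of $\eta$. Let $0\le\chi\le1$ be smooth, equal to $1$ on $[0,\alpha]$, and supported in $[-\alpha,2\alpha]$. Put $T=\theta/\nu$ and $\omega=e^{-2a}\chi(a/\nu)^2\le e^{2\nu\eta}$, and let
\[
Z=\int_0^T\!\!\int_0^T\ip{u_{t_1},\omega u_{t_2}}\,dt_1\,dt_2=\int m\,\chi(a/\nu)^2\ge\frac{\Theta(\alpha)-o(1)}\nu .
\]

Write $t=t_1+t_2$, $r=t_1/t$ and $k_t(y)=(4\pi t)^{-\nu}e^{-|y|^2/4t}$. For $\xi$ in the torus, $y\in\R^d$ and a standard Brownian bridge $\beta$ on $[0,1]$, let $X_\varsigma=\xi+\varsigma y+\sqrt{2t}\,\beta_\varsigma$. By the Feynman--Kac formula, $Z$ is the integral over $(\xi,y,t,r,\beta)$ of
\begin{equation}\label{eqWeight}
u(\xi)u(\xi+y)\cdot e^{Et}k_t(y)\cdot t\exp\Big(-t\int_0^1U(X_\varsigma)\,d\varsigma\Big)\omega(X_r).
\end{equation}
Let $\P$ be the probability measure obtained by dividing by $Z$. We need four estimates.

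\smallskip\noindent\emph{The times.} Each $t_i$ has density at most $\ip{u_{t_i},\phi}/Z=O(\nu)$. Moreover $\P(t_i\le s/\nu)=Z^{-1}\int m_s\chi(a/\nu)^2\le1/20+o(1)$.

\smallskip\noindent\emph{The bridge.} Relative to the law of a standard bridge, $\beta$ has density at most $Z^{-1}T^2e^{2ET+2\nu\eta}\|u\|^2\le e^{C\nu}$. For a standard bridge, $\exp(\sup|\beta|^2)$ has mean at most $e^{C\nu}$. So $\P(\sup|\beta|>C_1\sqrt\nu)=o(1)$ for an absolute constant $C_1$.

\smallskip\noindent\emph{The junction.} By Cauchy--Schwarz and~\eqref{eqFlux},
\begin{equation}\label{eqOmega}
\E|\nabla\log\omega(X_r)|=Z^{-1}\int v_\theta^2|\nabla\omega|\le\Big(\frac{6\alpha\nu+o(\nu)}Z\Big)^{1/2}\le(\eta^2+o(1))\nu .
\end{equation}

\smallskip\noindent\emph{The potential.} For $h\ge0$ let $I(h)=\E[t\int_0^1h(X_\varsigma)\,d\varsigma]$. Since $\omega v_\theta\le\phi$ and $e^{-t\cH}\phi\le\phi$,
\[
I(h)\le\frac2Z\int_0^T\ip{e^{-t'\cH}(hv),\phi}\,dt'\le\frac2Z\min\Big\{T\int hv\phi,\ \ip{\cH^{-1}(hv),\phi}\Big\}.
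\]
The first bound gives $I(U)=O(1)$. Now let $h=|\nabla U|^2/U$. This equals $4e^{-2a_\infty}|\nabla a_\infty|^2$ where $U<\Gamma$, and vanishes almost everywhere else. The first bound and~\eqref{eqFlux} give $I(h\1_{U<1})=O(1)$.

For the rest, let $\Psi$ be the concave function on $[0,\infty)$ with $\Psi(0)=\Psi'(1)=0$ and $\Psi''(b)=-b^{-2}\1_{[1/\Gamma,1]}(b)$. Then $0\le\Psi\le\log\Gamma$. With $b=v/\phi$,
\[
\cH(\phi\Psi(b))=\Psi'(b)\cH v+(\Psi(b)-b\Psi'(b))\cH\phi-\phi\Psi''(b)|\nabla b|^2\ge hv\1_{U\ge1}.
\]
So the second bound gives $I(h\1_{U\ge1})=O(\nu\log\nu)$. By Cauchy--Schwarz,
\begin{equation}\label{eqForce}
I(U)=O(1),\qquad I(|\nabla U|)=O(\sqrt{\nu\log\nu}).
\end{equation}

\smallskip
We now integrate by parts in $t$, with $(\xi,y,r,\beta)$ fixed. Let $\kappa=\kappa_0(t_1)\kappa_0(t_2)\1\{\sup|\beta|\le C_1\sqrt\nu\}$. Here $\kappa_0$ is piecewise linear, supported in $[s/\nu,T]$, and equal to $1$ except within $\nu^{-3/2}$ of the endpoints. The first two estimates give $\P(\kappa=1)\ge4/5$. On the support of $\kappa$ we have $\nu t\in[2s,2\theta]$ and $|\partial_tX_\varsigma|\le C\nu$. Set
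\[
D=\partial_t\log(e^{Et}k_t(y))=E-\frac\nu t+\frac{|y|^2}{4t^2}.
\]
Then $\partial_tD=-\nu/t^2-2(D-E)/t$, so $\partial_t(\kappa\tanh(D/\nu^2))=O(\nu^{3/2})$.

The product of~\eqref{eqWeight} and $\kappa\tanh(D/\nu^2)$ is Lipschitz and compactly supported in $t$, so its $t$-derivative integrates to zero. By~\eqref{eqOmega} and~\eqref{eqForce}, this gives
\[
\E[\kappa D\tanh(D/\nu^2)]\le O(\nu^{3/2})+C\nu\big(I(U)+I(|\nabla U|)+\E|\nabla\log\omega(X_r)|\big)\le C\eta^2\nu^2
\]
for large $d$. By Markov's inequality, with probability at least $1/2$ we have $\kappa=1$ and $|D|\le C\eta\nu^2$.

On this event $|y|^2=4\nu t-4t^2(E-D)$ is within $C\eta$ of $8\theta-16\theta^2x=1$. Since $\sV\le(\pi e/\nu)^\nu$, on the same event
\[
\nu^{-1}\log\big(\sV e^{Et}k_t(y)\big)\le2\theta x+\log\frac e{8\theta}-\frac1{8\theta}+C\eta=2g(x)+C\eta .
\]
Bound~\eqref{eqWeight} accordingly and put $r_1=1+C\eta$. Using~\eqref{eqSymbol} and the monotonicity of $g$, we find
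\[
\frac Z2\le e^{2\nu g(x)+C\eta\nu}\,\sV^{-1}\!\int_{|y|\le r_1}\ip{u,u(\cdot+y)}\,dy=e^{2\nu g(x)+C\eta\nu}r_1^d\ip{u,j(r_1\sqrt H)u}\le e^{2\nu g(x)+C'\eta\nu}\ip{u,Gu}.
\]
Here $\nu Z$ is bounded below and $g(x)=\tilde g(x)$. For $C'\eta<2\eps$ this contradicts~\eqref{eqFail}. \qed

\subsection{Optimality of the constant}

\begin{prop}\label{propSharp}
If $\zeta>3/2$, there are weights $0\le\varrho\le\zeta^\nu$ of bounded support such that $\sqrt\varrho K\sqrt\varrho$ has norm $1$ and lowest eigenvalue $-1+o(1)$.
\end{prop}

\begin{proof}
Choose $b\in(1/2,3/4)$ with $4b/(4b-1)<\zeta$, and a small $t>0$. Let $b_1=b-t$, $b_2=b+t$ and $S_i=\{b_i\le|x|^2\le b_i+d^{-3}\}$. Uniformly for $x\in S_i$, the fraction of $S_k$ covered by $B(x)$ is $(1+o(1))p_{ik}$, where $p_{ik}=p_{ki}$ is the measure of a spherical cap:
\[
p_{ik}=\Big(\frac{Q_{ik}}{4b_ib_k}+o(1)\Big)^\nu,\qquad Q_{ik}=2(b_i+b_k)-1-(b_i-b_k)^2 .
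\]
We have $Q_{12}^2-Q_{11}Q_{22}=8t^2(3-4b+2t^2)>0$, so $p_{11}p_{22}=o(p_{12}^2)$.

Let $\varrho$ be constant on each $S_i$ and zero elsewhere. Choose the masses $M_i=\sV^{-1}\int_{S_i}\varrho$ so that $M_1p_{11}=M_2p_{22}$ and $M_1M_2p_{12}^2=1$. Then $\varrho\le(4b/(4b-1)+O(t)+o(1))^\nu=o(\zeta^\nu)$. By Schur's test the diagonal blocks of $\sqrt\varrho K\sqrt\varrho$ have norm $o(1)$. The off-diagonal blocks have norm $1+o(1)$, as one sees by also testing on constants. Dividing $\varrho$ by the norm of the operator finishes the proof.
\end{proof}

\section{From temporal to spatial mixing}

\begin{proof}[Proof of Theorem~\ref{thmSSM}]
Constants may now depend on $d$ and $z$. Let $A=\Lam'_{\rm Int}$, which we may assume is nonempty, and let $h$ be the indicator of an event depending on $\eta\cap A$. Let $Q$ be a measurable subset of a unit cube with $\dist(Q,A)\ge n$, for an integer $n\ge1$. Put $h_Q=\1\{\eta\cap Q=\emptyset\}$. For every $S$ and $T$,
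\[
\Cov_{\mu_S}(h,h_Q)=\int_0^T\cE_S(h,e^{tL_S}h_Q)\,dt+\Cov_{\mu_S}(h,e^{TL_S}h_Q).
\]

Run the dynamics from $\eta$ and $\eta+x$, where $x\in A$, with the same proposed births and death clocks. A disagreement can reach $Q$ only along $n$ successive proposed births, each within distance $1$ of the previous point. Hence $|D_xe^{tL_S}h_Q|\le(zt)^n/n!$. With $T=n/(e^2z)$, the spectral gap gives
\[
|\Cov_{\mu_S}(h,h_Q)|\le\sigma(A)Te^{-n}+e^{-T/2}.
\]
Now $\mu_{S\setminus Q}$ is $\mu_S$ conditioned on $h_Q=1$, an event of probability at least $e^{-\sigma(Q)}$. As $|\Lam'|$ is bounded below, we get $|\mu_{S\setminus Q}(h)-\mu_S(h)|\le C|\Lam'|e^{-cn}$.

A maximal $1$-separated subset of $A$ has $O(|\Lam'|)$ points. So only $O(|\Lam'|n^d)$ cubes of the unit grid lie within distance $n+1$ of $A$. Pass from each of $\tau$ and $\tau'$ to $\tau\cup\tau'$ one cube at a time. Summing gives
\[
\|\mu_\Lam^\tau-\mu_\Lam^{\tau'}\|_{\Lam'}\le C|\Lam'|^2e^{-c\dist(\tau\triangle\tau',\Lam')}.
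\]
The left side is at most $1$, so it is also at most the square root of the right side.
\end{proof}

\section{Bounds on the critical density}

\begin{proof}[Proof of Theorem~\ref{thmDensity}]
We follow the method of~\cite{JJP,GKLP}. Let $z=\zeta^\nu$ and $\hat\rho=2^d\rho(\lam)$. Let $S$ be a large cube and suppose $B(x)\subset S$. Let $A$ be the part of $B(x)$ not blocked by centers outside $B(x)$, and put $t=\min\{\sigma(A),d\}$. Given the centers outside $B(x)$, those inside have law $\mu_A$. In particular,
\[
\P(x\in F)\ge\E e^{-\sigma(A)}\ge\E e^{-t}-e^{-d}.
\]

We claim that the mean number of centers under $\mu_A$ is at least $t-1$. We may assume $t\ge1$. By Lemma~\ref{lemRiesz}, two independent uniform points of $A$ are within distance $1$ with probability at most $2d^{-3}$. Lower the fugacity until $A$ has mass $t$, which can only decrease the mean. By~\eqref{eqGNZ} and a union bound, the mean is then at least $t(1-2td^{-3})\ge t-1$. Thus $\E|\eta\cap B(x)|\ge\E t-1$.

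Average over $x$, and let $S$ grow along a sequence attaining the lower limit that defines $\rho(\lam)$. The averages of $z\P(x\in F)$ and of $\E|\eta\cap B(x)|$ both tend to $\hat\rho$. Jensen's inequality then gives
\[
e^{-\hat\rho-1}\le\hat\rho/z+e^{-d},
\]
and hence $\hat\rho\ge\log z-\log(1+\log z)-1=(1-o(1))\frac d2\log\zeta$. By Theorem~\ref{thmMain} this fugacity is below $\lam_c(d)$ for large $d$. Letting $\zeta\uparrow3/2$ completes the proof.
\end{proof}

\end{document}
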